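\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Ku}{\mathcal{K}u}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}

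\title[A strong categorical Torelli theorem for hypersurfaces]{Equivalences of Kuznetsov components and a strong categorical Torelli theorem for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X,X'\subset\PP^n$ be reduced hypersurfaces of degree $3\le d\le n$, where $d$ does not divide $n+1$. If $d\le4$, assume that $X$ is not a cone. We prove that every Fourier--Mukai equivalence between their Kuznetsov components is induced by a projective isomorphism $X\to X'$, up to rotation and shift. This determines the group of Fourier--Mukai autoequivalences. We also prove that $X\cong X'$ as soon as the two components are equivalent as triangulated categories. Neither result requires smoothness. The main step characterizes the residue field among graded matrix factorizations as the case of equality in a lower bound for a single extension group.
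\end{abstract}

\maketitle

\section{Introduction}

The theorem of Bondal and Orlov \cite{BO} on a smooth Fano variety $X$ has two parts. The first says that $D^b(X)$ determines $X$. The second says that every autoequivalence of $D^b(X)$ is composed of an automorphism, a line bundle twist and a shift. For the Kuznetsov component $\Ku(X)\subset D^b(X)$, the analogue of the first part is the \emph{categorical Torelli problem}. The analogue of the second part is the following stronger question.

\begin{Ques}\label{q:main}
Does every equivalence $\Ku(X)\simeq\Ku(X')$ come from an isomorphism $X\cong X'$, up to the evident autoequivalences?
\end{Ques}

We answer this question for Fourier--Mukai equivalences and all smooth Fano hypersurfaces of degree at least three whose Kuznetsov component is not Calabi--Yau. The answer extends to singular hypersurfaces. We work over $\CC$, and all functors are $\CC$-linear.

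\subsection{Hypersurfaces in projective space}
For a hypersurface $X\subset\PP^n$ of degree $d\le n$, put
\[
\Ku(X)=\langle\cO_X,\cO_X(1),\dots,\cO_X(n-d)\rangle^\perp\subset D^b(\operatorname{coh}X).
\]
This category has an autoequivalence $\bO$, the \emph{rotation functor}, with $\bO^d\cong[2]$; see Theorem~\ref{thm:orlov}. An equivalence of Kuznetsov components is of \emph{Fourier--Mukai type} if it lifts to the natural dg enhancements. For smooth hypersurfaces this is the usual notion, by \cite{Toen}. We call an equivalence \emph{standard} if it is isomorphic to $\bO^a[b]\circ\phi_*$ for some integers $a,b$ and some projective isomorphism $\phi\colon X\to X'$.

Lin, Rennemo and Zhang \cite{LRZ} proved that a Fourier--Mukai equivalence $\Ku(X)\simeq\Ku(X')$ between smooth hypersurfaces forces $X\cong X'$ when $d\nmid n+1$, except possibly for quartics in $\PP^{4k+1}$. Lin and Zhang \cite{LZ26} recently removed this exception. Our main result describes the equivalence itself. It also frees the Torelli statement from both the smoothness and the Fourier--Mukai hypothesis.

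\begin{thm}\label{thm:main}
Let $X,X'\subset\PP^n$ be reduced hypersurfaces of degree $3\le d\le n$, with $d\nmid n+1$. If $d\le4$, assume that $X$ is not a cone. Let $\Phi\colon\Ku(X)\to\Ku(X')$ be an exact equivalence.
\begin{enumerate}
\item The hypersurfaces $X$ and $X'$ are projectively isomorphic.
\item If $\Phi$ is of Fourier--Mukai type, then $\Phi\cong\bO^a[b]\circ\phi_*$ is standard. The isomorphism $\phi$ is unique, and $(a,b)$ is unique modulo $(d,-2)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:aut}
Let $X\subset\PP^n$ be a smooth hypersurface of degree $3\le d\le n$, with $d\nmid n+1$. The group of Fourier--Mukai autoequivalences of $\Ku(X)$ is
\[
\Aut(X)\times\langle\bO,[1]\rangle\cong
\begin{cases}
\Aut(X)\times\ZZ,& d\text{ odd},\\
\Aut(X)\times\ZZ\times\ZZ/2,& d\text{ even}.
\end{cases}
\]
\end{cor}

The hypothesis $d\nmid n+1$ cannot simply be dropped. Part (1) fails for cubic fourfolds, and part (2) fails also for cubic sevenfolds (Remark~\ref{rem:sharp}).

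\subsection{The Calabi--Yau case}
When $d$ divides $n+1$, the same method gives a criterion for an equivalence to be standard.

\begin{thm}\label{thm:criterion}
Let $X,X'$ be as in Theorem~\ref{thm:main}, but allow $d$ to divide $n+1$. A Fourier--Mukai equivalence $\Ku(X)\to\Ku(X')$ is standard if and only if it commutes with $\bO^a$ for some integer $a$ not divisible by $d$. If an arbitrary exact equivalence commutes with such a power, then $X\cong X'$.
\end{thm}

\subsection{Reconstruction of the residue field}
Orlov's theorem identifies $\Ku(X)$ with the category of graded matrix factorizations of an equation of $X$. The proofs in \cite{LRZ,LZ26} extract a part of the Jacobian ring from this category. We instead follow the strategy of \cite{BO} and look for point objects. Their role is played by the twists of the residue field $k$.

Put $t=\gcd(d,n+1)$. As in \cite{LZ25,LRZ}, the Serre functor shows that an equivalence commutes with the grading twist $(t)$. So we must recognize $k$ from its extensions with its twists by multiples of $t$. For $t=1$ this is easy. For $t\ge2$ we prove (Theorem~\ref{thm:point}) that a factorization $F$ which shares certain vanishing properties with $k$ satisfies
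\[
\dim\Hom\bigl(F,F(-t)[t]\bigr)\ge\binom{n+1}{t},
\]
with equality only when $F$ is a twist of a shift of $k$.

To prove this, we degenerate the equation of $X$ to zero and carry $F$ along without changing its extension groups. Rigidity makes the limit equivariant under $\SL_{n+1}$. A Weyl group element then produces an extension class of extremal weight, and this weight is too large unless $F$ is the residue field.

\subsection{Further questions}
We do not determine all equivalences when $d\mid n+1$. In that case $t=d$, so the deformation parameters of Section~\ref{sec:point} have degree zero, and the deformation is only formal.

\begin{Ques}
Suppose that $X,X'$ are smooth, that $d\le n$ divides $n+1$, and that the Calabi--Yau dimension $(n+1)(d-2)/d$ is at least four. Is every Fourier--Mukai equivalence $\Ku(X)\to\Ku(X')$ standard?
\end{Ques}

It would also be interesting to answer Question~\ref{q:main} for the weighted hypersurfaces of \cite{LRZ}, which we do not treat.

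\subsection{Related work}
For smooth cubic threefolds, part (1) of Theorem~\ref{thm:main} is due to Bernardara, Macr\`i, Mehrotra and Stellari \cite{BMMS}. Part (2) and Corollary~\ref{cor:aut} are due in that case to Feyzbakhsh, Liu and Zhang \cite{FLZ} and to Ziqi Liu \cite{Liu}.

Huybrechts and Rennemo \cite{HR} and Pirozhkov \cite{Pir} reconstruct smooth hypersurfaces from the pair $(\Ku(X),\bO)$. See also \cite{LZ25}, and \cite{Lin} for the weighted case. Theorem~\ref{thm:criterion} needs only a power of $\bO$, and it identifies the functor. For $d\mid n+1$, Lin and Zhang \cite{LZ26} prove categorical Torelli for smooth hypersurfaces of sufficiently large degree; our results do not imply this.

We use the higher homotopies of Shamash and Eisenbud \cite{Eis}. We also use the familiar principle that rigid objects are equivariant; compare \cite{Pol}.

\subsection{Organization of the paper}
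Section~\ref{sec:mf} fixes conventions and proves three lemmas on matrix factorizations. Section~\ref{sec:point} characterizes the residue field. Section~\ref{sec:torelli} recovers the hypersurface from an exact equivalence. Section~\ref{sec:fm} determines the kernel of a Fourier--Mukai equivalence and completes the proofs of the results above.

\section{The category of graded matrix factorizations}\label{sec:mf}

Fix integers $N\ge3$ and $d\ge3$. In the applications, $N=n+1$. Let $V$ be a vector space with basis $\xi_1,\dots,\xi_N$, and let $x_1,\dots,x_N$ be the dual basis. Put $S=\CC[x_1,\dots,x_N]$ and $\fm=(x_1,\dots,x_N)$. A form in $S_d$ is a \emph{cone} if its partial derivatives are linearly dependent.

\subsection{Conventions}
We combine the internal and cohomological degrees in the group
\[
\Gamma=\ZZ^2/\ZZ(d,-2).
\]
An element $(a,b)$ is determined by its \emph{charge} $2a+db$ and its \emph{parity} $b\bmod2$. Brackets denote supercommutators with respect to the parity. The variables $x_i$ have degree $(1,0)$.

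A \emph{factorization} of $f\in S_d$ is a finitely generated $\Gamma$-graded $S$-module $E$ with an endomorphism $\delta$ of degree $(0,1)$ such that $\delta^2=f$. It is a \emph{matrix factorization} if $E$ is free, and it is \emph{minimal} if moreover $\delta E\subset\fm E$. Let $\MF(f)$ be the homotopy category of matrix factorizations. Every object has a minimal representative, unique up to isomorphism. For $\gamma=(a,b)$ we write $E(\gamma)=E(a)[b]$ and
\[
\Ext^\gamma(E,F)=H^\gamma\Hom_S(E,F)=\Hom(E,F(\gamma)).
\]
Each graded piece of $\Hom_S(E,F)$ is finite-dimensional, and the charges that occur are bounded below.

For $f\ne0$, the category $\MF(f)$ is equivalent to the absolute derived category of factorizations, and to the graded singularity category of $S/(f)$ \cite{Orl,BFK}. Thus every factorization defines an object of $\MF(f)$, and short exact sequences give triangles. The formula for $\Ext^\gamma(E,F)$ holds whenever $E$ is free. A finitely generated graded $S/(f)$-module is a factorization with $\delta=0$, and it is zero in $\MF(f)$ if it has finite projective dimension over $S/(f)$.

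\begin{thm}[{\cite[Theorem 3.11]{Orl}}]\label{thm:orlov}
If $X=\{f=0\}\subset\PP(V)$ has degree $d<N$, then $\Ku(X)\simeq\MF(f)$.
\end{thm}

No smoothness is needed here. The equivalence is built from inclusions and quotient functors of derived categories of graded $S/(f)$-modules. It therefore lifts to the dg enhancements and is compatible with linear changes of coordinates. We define $\bO$ as the autoequivalence corresponding to $(1)$. For smooth $X$ it is the twist by $\cO_X(1)$ followed by the projection to $\Ku(X)$; see \cite{BFK,HR}.

\subsection{The residue field}
Suppose that $0\ne f=\sum_{i\in I}x_if_i$. The \emph{Koszul factorization}
\[
L_I=S\otimes\textstyle\bigwedge(\theta_i:i\in I),\qquad
\deg\theta_i=(1,-1),\qquad
\delta=\sum_{i\in I}\bigl(x_i\,\partial/\partial\theta_i+f_i\theta_i\bigr),
\]
is minimal, and its projection to $S/(x_i:i\in I)$ is an isomorphism in $\MF(f)$. For $I=\{1,\dots,N\}$ it represents $k=S/\fm$. In this case $\Hom_S(L_I,k)=\bigwedge V$ has zero differential, so
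\begin{equation}\label{eq:extk}
\Ext^\bullet(k,k)=\textstyle\bigwedge V,\qquad
\bigwedge^pV=\Ext^{(-p,p)}(k,k).
\end{equation}
The summand $\bigwedge^pV$ has charge $p(d-2)$ and parity $p$. Composition is the wedge product (compare \cite{Dyc}). Indeed, write $f_i=\sum_jx_jf_{ij}$. Then $\xi_i$ is represented by the closed operator $\partial/\partial\theta_i-\sum_jf_{ij}\theta_j$, and $f_{ij}\in\fm$ because $d\ge3$.

\begin{lem}\label{lem:linear}
Let $f\neq0$ and $F\in\MF(f)$. Suppose that $\Hom(F,F)=\CC$ and that every linear form induces the zero morphism $F\to F(1)$. Then $F\cong k(\gamma)$ for some $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
Take $F$ minimal. The factorization $F/x_1F$ is the cone of $x_1\colon F(-1)\to F$, so it is isomorphic to $F\oplus F(-1)[1]$. Hence linear forms act as zero on it too. Repeating this with $x_2,\dots,x_N$, we find that $F$ is a summand of $F/\fm F$, which is a direct sum of objects $k(\gamma)$. So some composition $F\to k(\gamma)\to F$ is nonzero. Both objects have endomorphism ring $\CC$, so they are isomorphic.
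\end{proof}

\subsection{The Serre functor and natural transformations}
Let $\MF_0(f)\subset\MF(f)$ be the full subcategory of objects $E$ for which $\bigoplus_b\Hom(E,E[b])$ is finite-dimensional. Exact equivalences preserve these subcategories. Since $(d)=[2]$, an object lies in $\MF_0(f)$ exactly when a power of $\fm$ acts on it null-homotopically. The next lemma is a form of Auslander's duality.

\begin{lem}\label{lem:serre}
The functor $(-N)[N]$ is a Serre functor of $\MF_0(f)$. Consequently, every exact equivalence $\MF(f)\to\MF(g)$, with $f,g\in S_d$, commutes on $\MF_0(f)$ with the twist by $\gcd(d,N)$.
\end{lem}

\begin{proof}
Let $E,F\in\MF_0(f)$ and $A=\Hom_S(E,F)$. Each localization $A[x_i^{-1}]$ is contractible. Tensoring with the \v Cech complex of $x_1,\dots,x_N$ therefore gives a natural isomorphism $H^0(A)\cong H^{-N}(A\otimes_SH^N_\fm(S))$. The graded dual of $H^N_\fm(S)$ is $S(-N)$, and $\Hom_S(A,S)=\Hom_S(F,E)$. Hence $\Hom(E,F)^*\cong\Hom(F,E(-N)[N])$.

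An exact equivalence commutes with Serre functors and with shifts. It thus commutes with $(N)$ and with $(d)=[2]$.
\end{proof}

\begin{lem}\label{lem:natural}
Let $f\ne0$, and let $t$ be a proper divisor of $d$. If $(d,t)$ is $(3,1)$ or $(4,2)$, assume that $f$ is reduced and not a cone. Then every natural transformation $\eta\colon\id\to(t)$ on $\MF_0(f)$ vanishes on all the objects $k(\gamma)$.
\end{lem}

\begin{proof}
After conjugating $\eta$ by $(\gamma)$, it suffices to treat $k$. By \eqref{eq:extk}, the group $\Hom(k,k(t))$ is zero unless $2t=p(d-2)$ for some even $p$. Since $2t\le d$, this forces $p=2$, and $(d,t)$ is $(3,1)$ or $(4,2)$. In these cases $\eta_k$ is a bivector $\omega\in\bigwedge^2V$.

Write $f'(v)\in V^*$ for the differential of $f$ at $v\in V$, and $\iota_v$ for contraction with $f'(v)$. Suppose that $f(v)=0$ and $f'(v)\neq0$. Choose coordinates with $v=\xi_1$. Then $f=\sum_{i\ge2}x_if_i$, and the factorization $L=L_{\{2,\dots,N\}}$ represents $\CC[x_1]$. We have $\Ext^\bullet(L,k)=\bigwedge(V/\CC v)$, while $\Ext^\bullet(L,L)$ is the cohomology of
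\[
\Hom_S(L,\CC[x_1])=\textstyle\bigwedge(V/\CC v)\otimes\CC[x_1]
\]
with differential $\pm x_1^{d-1}\iota_v$. This cohomology is finite-dimensional, so $L\in\MF_0(f)$.

Let $\pi\colon L\to k$ be the projection. The map $\Ext^\bullet(L,L)\to\Ext^\bullet(L,k)$ induced by $\pi$ sets $x_1=0$, so its image is killed by $\iota_v$. The map $\Ext^\bullet(k,k)\to\Ext^\bullet(L,k)$ is the quotient map, because $L$ is a subfactorization of $L_{\{1,\dots,N\}}$ when we take $f_1=0$. The equality $\omega\circ\pi=\pi(t)\circ\eta_L$ now gives $\iota_v\omega\in\CC v$.

Thus $v\mapsto(\iota_v\omega)\wedge v$ is a $\bigwedge^2V$-valued form of degree $d$ that vanishes at the smooth points of $\{f=0\}$. As $f$ is reduced, this form equals $f(v)\omega'$ for a constant bivector $\omega'$. Then $\omega'\wedge v=0$ for all $v$, so $\omega'=0$ because $N\ge3$.

It follows that $\iota_v\omega$ is a multiple of $v$ for every $v\neq0$. The functional $f'(v)$ kills $\iota_v\omega$ and takes the value $d\cdot f(v)$ on $v$. Hence $\iota_v\omega=0$ whenever $f(v)\ne0$. Since $f$ is not a cone, the corresponding functionals $f'(v)$ span $V^*$. Therefore $\omega=0$.
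\end{proof}

\section{Reconstruction of the residue field}\label{sec:point}

\begin{thm}\label{thm:point}
Let $t\ge2$ be a divisor of $d$ with $2t\le d$ and $2t\le N$. Let $0\ne g\in S_d$, and suppose that $F\in\MF(g)$ satisfies the following conditions.
\begin{enumerate}
\item[(a)] $\Hom(F,F)=\CC$, and $\Hom(F,F(-jt))=0$ for all $j>0$.
\item[(b)] $\Hom(F,F(-jt)[1])=0$ for all $j\ge0$.
\item[(c)] Every $P\in S_t$ induces the zero morphism $F\to F(t)$.
\end{enumerate}
Then $\dim\Hom(F,F(-t)[t])\ge\binom Nt$. Equality holds if and only if $F\cong k(\gamma)$ for some $\gamma\in\Gamma$.
\end{thm}

The object $k$ satisfies (a)--(c). For (b), note that a nonzero class in degree $(-jt,1)$ would lie in $\bigwedge^pV$ with $p$ odd, $t\mid p$ and $p(d-2)\le d$. This is impossible, since $p\ge3$ and $d\ge4$.

For the proof, fix a matrix factorization $(F,\delta)$ as in the theorem.

\subsection{Deformation along the forms of degree $t$}
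Let $P_1,\dots,P_r$ be a basis of $S_t$, and let $q_1,\dots,q_r$ be variables of degree $(d-t,0)$. Put
\[
T=S[q_1,\dots,q_r],\qquad F[q]=F\otimes_ST,\qquad W=\sum_iq_iP_i.
\]
The \emph{order} of a term is its degree as a polynomial in the $q_i$.

\begin{lem}\label{lem:deform}
There is a $T$-linear endomorphism $D$ of $F[q]$, of degree $(0,1)$, with $D|_{q=0}=\delta$ and
\[
D^2=g+W+\beta(q).
\]
Here $\beta$ is a quadratic form with constant coefficients, and $\beta=0$ unless $d=2t$.
\end{lem}

\begin{proof}
We construct $D=\sum_jD_j$, with $D_j$ of order $j$. Take $D_0=\delta$. By (c) we can choose $D_1$ with $[\delta,D_1]=W$.

Let $j\ge2$, and suppose that $D_{<j}=\sum_{i<j}D_i$ satisfies the equation in orders less than $j$. Put $o_j=\sum_{0<i<j}D_iD_{j-i}$. Taking terms of order $j$ in $[D_{<j},D_{<j}^2]=0$ gives $[\delta,o_j]=0$. The coefficients of $o_j$ thus define classes in $\Hom(F,F(d-j(d-t)))$.

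The integer $d-j(d-t)$ is a multiple of $t$. It is negative unless $j=2$ and $d=2t$, in which case it is zero. By (a), we can solve $[\delta,D_j]+o_j=0$, or in the exceptional case $[\delta,D_2]+o_2=\beta(q)$ for some $\beta$.

The coefficients of $D_j$ have charge $d-2j(d-t)$. Hence $D_j=0$ for large $j$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $u\in\End_T(F[q])$ have degree $(0,1)$, and suppose that $[D,u]\in\CC[q]\cdot\id$. Then $u=[D,v]$ for some $v$ of degree zero. In particular, $[D,u]=0$.
\end{lem}

\begin{proof}
Let $u_j$ be the term of lowest order in $u$. Then $[\delta,u_j]\in\CC[q]\cdot\id$. Since $\id_F$ is not null-homotopic, $[\delta,u_j]=0$. The coefficients of $u_j$ have degree $(-j(d-t),1)$, so (b) gives $u_j=[\delta,v_j]$. Replacing $u$ by $u-[D,v_j]$ raises the lowest order and does not change $[D,u]$. Only finitely many orders occur in a given degree, so the process terminates.
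\end{proof}

\begin{lem}\label{lem:beta}
We have $\beta=0$ also when $d=2t$.
\end{lem}

\begin{proof}
Let $J\subset T$ be the ideal of elements that act null-homotopically on $(F[q],D)$. A quadratic form in $q$ has degree $(d,0)=(0,2)$. So by Lemma~\ref{lem:rigid}, no nonzero quadratic form in $q$ belongs to $J$.

For a derivation $e$ of $T$, differentiating the matrix of $D$ gives $[D,e(D)]=e(D^2)$. Therefore $J$ contains
\begin{equation}\label{eq:J}
P_i+\frac{\partial\beta}{\partial q_i}
\qquad\text{and}\qquad
e(g)+\sum_iq_i\,e(P_i),
\end{equation}
for every $i$ and every linear vector field $e$ on $V$.

Define $B_q\in S_t^*$, depending linearly on $q$, by $B_q(P_i)=-\partial\beta/\partial q_i$. Then $P\equiv B_q(P)$ modulo $J$ for all $P\in S_t$. If $\sum c_{ij}P_iP_j=0$ in $S$, the quadratic form $\sum c_{ij}B_q(P_i)B_q(P_j)$ lies in $J$, and so it vanishes. The Veronese variety is cut out by these quadrics. Hence every $B_q$ is the evaluation $\operatorname{ev}_p$ at some point $p\in V$.

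Suppose that $\beta\ne0$. The Veronese variety contains no line, since $t\ge2$. Thus $B_q=\ell(q)\operatorname{ev}_p$ for a fixed $p\ne0$ and a nonzero linear form $\ell$. As $S_d=S_t\cdot S_t$, the second element of \eqref{eq:J} is congruent modulo $J$ to
\[
e(g)(p)\,\ell(q)^2+\ell(q)\sum_iq_i\,e(P_i)(p).
\]
This quadratic form must vanish. So $\sum_iq_i\,e(P_i)(p)$ is a multiple of $\ell$ for every $e$. In other words, the functionals $P\mapsto e(P)(p)$ on $S_t$ are all proportional. But they are the directional derivatives at $p$, which span a space of dimension $N$. This is a contradiction.
\end{proof}

\subsection{Degeneration to an equivariant complex}
By an \emph{equivariant complex} we mean a matrix factorization of $0$ with an action of $\SL(V)$ that preserves the grading, commutes with the differential, and is compatible with the action on $S$.

\begin{prop}\label{prop:degenerate}
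There is an equivariant complex $C$ with finite-dimensional cohomology such that $\Ext^\gamma(C,C)\cong\Ext^\gamma(F,F)$ for all $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
Since $d\ge2t$, we can write $g=\sum_{i,j}G_{ij}P_iP_j$ with $G_{ij}\in S_{d-2t}$. Put $G_i=\sum_jG_{ij}P_j$. The substitution $q_i\mapsto q_i-G_i$ is a graded automorphism of $T$ taking $g+W$ to $W$. It takes $D$ to an operator $D'$ with $D'^2=W$. For $s\in\CC$, define endomorphisms of the $S$-module $F$ by
\[
\delta_s=D'|_{q=sG},\qquad h_i=\frac{\partial D'}{\partial q_i}\Big|_{q=sG}.
\]
Then $\delta_1=\delta$ and
\[
\delta_s^2=sg,\qquad[\delta_s,h_i]=P_i,\qquad\frac{d\delta_s}{ds}=\sum_iG_ih_i.
\]
Let $C=(F,\delta_0)$. Its cohomology is finitely generated and killed by $S_t$, hence finite-dimensional.

\emph{Extension groups.} On $\End_S(F)$ consider the differential $\partial_s=[\delta_s,-]$ and the operator of degree zero
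\[
\Theta_s(u)=\sum_{i,j}G_{ij}\,h_j\,[h_i,u].
\]
Since $[\delta_s,h_i]=P_i$ is central, the Jacobi identity gives $\partial_s[h_i,u]=-[h_i,\partial_su]$. Therefore
\[
\partial_s\Theta_s(u)-\Theta_s\partial_s(u)=\sum_{i,j}G_{ij}P_j[h_i,u]=\frac{d\partial_s}{ds}(u).
\]
On each finite-dimensional graded piece, solve the linear differential equation $dU_s/ds=-\Theta_sU_s$ with $U_0=\id$. The operators $U_s$ are invertible, and $U_s^{-1}\partial_sU_s$ is independent of $s$. So the complexes $(\End_S(F),\partial_0)$ and $(\End_S(F),\partial_1)$ are isomorphic over $\CC$.

\emph{Equivariance.} Let $\SL(V)$ act on the $q_i$ dually to the $P_i$, so that $W$ is invariant. Let $\mathfrak a$ be the Lie algebra of pairs $(e,\nabla)$, where $e\in\fsl(V)$ and $\nabla$ is a $\CC$-linear endomorphism of $F[q]$ of degree zero satisfying
\[
\nabla(am)=e(a)m+a\nabla(m)\quad(a\in T,\ m\in F[q]),\qquad[\nabla,D']=0.
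\]
It is finite-dimensional, because $\nabla$ is determined by $e$ and by its values on a homogeneous basis.

We claim that $\mathfrak a\to\fsl(V)$ is surjective. Given $e$, a homogeneous basis provides an operator $\nabla_0$ that obeys the Leibniz rule. The operator $[\nabla_0,D']$ is $T$-linear of degree $(0,1)$, and it is closed because $e(W)=0$. By Lemma~\ref{lem:rigid}, transported to $D'$, it equals $[D',v]$ for some $T$-linear $v$ of degree zero. Then $(e,\nabla_0+v)\in\mathfrak a$, as claimed.

By Levi's theorem the surjection splits. Thus $\fsl(V)$ acts on $(F[q],D')$, and hence on its quotient $C$ by the $q_i$. The graded pieces of $C$ are finite-dimensional and $\SL(V)$ is simply connected, so the action integrates.
\end{proof}

\subsection{An extension class of extremal weight}

\begin{prop}\label{prop:extremal}
Let $1\le t\le N/2$. Let $C$ be an equivariant complex with finite-dimensional cohomology $H$, and assume that $\Ext^\bullet(C,C)\neq0$. Then
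\[
\dim\Ext^{(-t,t)}(C,C)\ge\binom Nt.
\]
If equality holds, then $\Ext^\bullet(C,C)\cong\bigwedge V$ as graded vector spaces, with $V$ in degree $(-1,1)$.
\end{prop}

\begin{proof}
\emph{Step 1: a finite-dimensional model.} Put $\Lambda=\bigwedge V$, with $V$ in degree $(-1,1)$. Write $\delta_C$ for the differential of $C$. Give the right $\Lambda$-module $C\otimes\Lambda$ the differential $\delta_C+\sum_ix_i\otimes\xi_i$. Its endomorphism complex is $\End_\CC(C)\otimes\Lambda$.

With only the differential $[\sum_ix_i\otimes\xi_i,-]$, this is the Koszul complex computing the $\Ext$ groups of the underlying graded $S$-module $C$ with itself. As $C$ is free, it is a finite resolution of $\End_S(C)$. So the inclusion $\End_S(C)\to\End_\CC(C)\otimes\Lambda$ is a quasi-isomorphism for the total differentials.

Choose an $\SL(V)$-equivariant contraction of the complex of vector spaces $C$ onto $H$. Apply the homological perturbation lemma \cite{Cra} to the perturbation $\sum_ix_i\otimes\xi_i$. The series involved are finite, since this perturbation raises the exterior degree. We obtain a $\Lambda$-linear homotopy equivalence between $C\otimes\Lambda$ and $H\otimes\Lambda$, where the latter has an $\SL(V)$-invariant differential
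\[
\mu\in\End(H)\otimes\textstyle\bigwedge^{\ge1}V.
\]
Hence $\Ext^\bullet(C,C)$ is the cohomology of
\[
\cM=\bigl(\End(H)\otimes\Lambda,\ [\mu,-]\bigr),
\]
a finite-dimensional complex of representations of $\SL(V)$. In particular $H\ne0$. Put $U=H^{(-t,t)}(\cM)$.

\emph{Step 2: the class.} Let $V_0$ be the span of $\xi_{2t+1},\dots,\xi_N$. Define $\lambda\in\fsl(V)$ and $w\in\SL(V)$ by
\[
\lambda\xi_i=\xi_i,\quad\lambda\xi_{t+i}=-\xi_{t+i},\quad w\xi_i=\xi_{t+i},\quad w\xi_{t+i}=-\xi_i\qquad(1\le i\le t),
\]
with $\lambda=0$ and $w=\id$ on $V_0$. Then $w\lambda w^{-1}=-\lambda$.

Let $m$ be the largest eigenvalue of $\lambda$ on $H$. The smallest is $-m$, and $w$ maps the eigenspace $H_{-m}$ isomorphically to $H_m$. Put $\omega=\xi_1\wedge\dots\wedge\xi_t$. The largest eigenvalue of $\lambda$ on $\cM$ is $2m+t$, and its eigenspace is the subcomplex
\[
\cM_{\rm top}=\Hom(H_{-m},H_m)\otimes\bigl(\omega\wedge\textstyle\bigwedge V_0\bigr).
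\]
It is a direct summand of the complex $\cM$. Let $\pi\in\End(H)$ be the projector onto $H_{-m}$, and set
\[
z=w\pi\otimes\omega\in\cM_{\rm top}.
\]
This element has degree $(-t,t)$.

Write $\mu=\mu_0+\mu'$, where $\mu_0\in\End(H)\otimes\bigwedge^{\ge1}V_0$ and $\mu'$ lies in the ideal generated by $\xi_1,\dots,\xi_{2t}$. Both summands are invariant under $\lambda$ and $w$. In particular $[\mu',z]\in\cM_{\rm top}$. On the other hand, each nonzero exterior monomial in $[\mu',z]$ contains some $\xi_j$ with $t<j\le2t$, and no monomial in $\cM_{\rm top}$ does. Thus $[\mu',z]=0$.

Since $\lambda$ and $w$ act trivially on $V_0$, the coefficients of $\mu_0$ in $\End(H)$ commute with $\lambda$ and $w$, and hence with $w\pi$. Thus $[\mu_0,z]=0$, and $z$ is closed.

Every element of $\cM_{\rm top}$ has exterior degree at least $t$, and the differential raises the exterior degree. So $z$ is not a boundary. We have found a nonzero class in $U$ with $\lambda$-eigenvalue $2m+t$.

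\emph{Step 3: counting weights.} A central element $\zeta\cdot\id\in\SL(V)$ commutes with $w\pi$, so it multiplies $z$ by $\zeta^t$. Therefore $U$ contains an irreducible representation with the same central character as $\bigwedge^tV$.

The highest weight of $\bigwedge^tV$ is minuscule, so it is the least dominant weight in its class modulo the root lattice. It therefore occurs in every irreducible representation with that central character \cite[Sections 13 and 21.3]{Hum}. So do all of its $\binom Nt$ conjugates under the Weyl group. This proves that $\dim U\ge\binom Nt$.

Suppose that equality holds. Then $U$ has exactly the weights of $\bigwedge^tV$. On these weights $\lambda$ takes values at most $t$, so $m=0$. Thus $\lambda$ acts trivially on $H$, and so does the simple Lie algebra $\fsl(V)$. The invariant element $\mu$ then lies in $\End(H)\otimes\bigwedge^NV$.

Since $0<t<N$, it follows that $\End(H)^0\otimes\bigwedge^tV$ injects into $U$, where $\End(H)^0$ denotes the endomorphisms of degree zero. As $\dim\End(H)^0\ge\dim H$, we get $\dim H=1$. So $\cM=\Lambda$, with zero differential.
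\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
The inequality follows from Propositions~\ref{prop:degenerate} and~\ref{prop:extremal}, and $k(\gamma)$ gives equality by \eqref{eq:extk}. Conversely, if equality holds, then $\Ext^\bullet(F,F)\cong\bigwedge V$. The degree $(1,0)$ is even and has charge $2$, so it does not occur in $\bigwedge V$ when $d\ge4$. Hence $\Hom(F,F(1))=0$, and Lemma~\ref{lem:linear} applies.
\end{proof}

\section{Categorical Torelli theorem for reduced hypersurfaces}\label{sec:torelli}

The results of the introduction follow from one statement about matrix factorizations, which does not require $d<N$.

\begin{thm}\label{thm:mf}
Let $t$ be a proper divisor of $d$ with $2t\le N$, and let $f,g\in S_d$ be nonzero and reduced. If $(d,t)$ is $(3,1)$ or $(4,2)$, assume that $f$ is not a cone. Let $\Phi\colon\MF(f)\to\MF(g)$ be an exact equivalence that commutes with $(t)$ on $\MF_0(f)$.
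\begin{enumerate}
\item There is $\psi\in\GL(V)$ with $g\circ\psi=f$.
\item If $\Phi$ lifts to the dg categories of matrix factorizations, then $\Phi\cong(\gamma)\circ\psi_*$ for some such $\psi$ and some $\gamma\in\Gamma$.
\end{enumerate}
\end{thm}

By Lemma~\ref{lem:serre}, the theorem applies to every exact equivalence when neither of $d$ and $N$ divides the other, with $t=\gcd(d,N)$. We prove (1) here and (2) in the next section.

\begin{prop}\label{prop:fix}
There is $\gamma\in\Gamma$ such that $\Phi(k(-i))\cong k(-i)(\gamma)$ for all $i\in\ZZ$.
\end{prop}

\begin{proof}
Put $F=\Phi(k(-i))$. For all integers $j$ and $b$ we have
\[
\Hom(F,F(jt)[b])\cong\Hom(k,k(jt)[b]).
\]
Multiplication by $P\in S_t$ is a natural transformation $\id\to(t)$ on $\MF_0(g)$. Transporting it by $\Phi$ gives a natural transformation $\id\to(t)$ on $\MF_0(f)$, which vanishes on $k(-i)$ by Lemma~\ref{lem:natural}. So $P$ acts as zero on $F$. By Lemma~\ref{lem:linear} if $t=1$, and by Theorem~\ref{thm:point} if $t\ge2$, we get $F\cong k(\gamma_i)$ for some $\gamma_i\in\Gamma$.

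The space $\Hom(k(-i),k(-i-1)[1])=V$ has dimension $N>1$. By \eqref{eq:extk}, it follows that
\[
\gamma_{i+1}-\gamma_i+(0,1)=(-p_i,p_i)\qquad\text{with }p_i\ge1.
\]
We also have $\gamma_{i+d}=\gamma_i-(0,2)$, because $\Phi$ commutes with shifts. Summing over $d$ consecutive indices and taking charges gives $d(d-2)=(d-2)\sum p_i$. Hence every $p_i$ equals $1$, and $\gamma_i=\gamma_0+(-i,0)$.
\end{proof}

After composing $\Phi$ with a twist and a shift, we assume from now on that $\gamma=0$. Fix isomorphisms $\Phi(k(-i))\cong k(-i)$. Then $\Phi$ induces automorphisms $\phi_i$ of $\Hom(k(-i),k(-i-1)[1])=V$. Applying $\Phi$ to the relation $v\wedge v=0$ gives $\phi_{i+1}(v)\wedge\phi_i(v)=0$ for all $v\in V$. Therefore
\begin{equation}\label{eq:prop}
\phi_i\in\CC^*\cdot\phi_0\qquad\text{for all }i.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mf}(1)]
For $0\ne v\in V$, let $M_j(v)=\CC[s]/(s^j)$, with a linear form $x$ acting by $x(v)s$. This is a graded $S/(f)$-module if $j\le d$ or $f(v)=0$. Let $\sigma_j\colon k(1-j)\to M_j(v)$ be the inclusion of the socle. Whenever $M_{j+1}(v)$ is an $S/(f)$-module, there is a triangle
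\[
k(-j)\xrightarrow{\ \sigma_{j+1}\ }M_{j+1}(v)\longrightarrow M_j(v)\xrightarrow{\ e_j\ }k(-j)[1],
\]
and $e_j\circ\sigma_j=\pm v$.

If $f(v)=0$, the case $j=d$ shows that $M_d(v)$ is nonzero in $\MF(f)$. If $f(v)\ne0$, then $M_d(v)$ is the quotient of $S/(f)$ by a regular sequence of $N-1$ linear forms, so it is zero in $\MF(f)$. Thus
\begin{equation}\label{eq:detect}
f(v)=0\iff M_d(v)\not\cong0\ \text{ in }\MF(f).
\end{equation}

By \eqref{eq:extk}, $\Hom(k,k(-a)[1])=0$ for $a\ge2$, since this degree is odd and has charge less than $d-2$. The quotient of $M_j(v)$ by its socle is an iterated extension of $k,\dots,k(2-j)$. Hence a morphism $M_j(v)\to k(-j)[1]$ is determined by its composition with $\sigma_j$. All of these statements also hold for $g$.

Put $v'=\phi_0(v)$, and use primes for the morphisms attached to $g$ and $v'$. We claim that for $1\le j\le d$ there is an isomorphism $\Phi(M_j(v))\cong M_j(v')$ taking $\Phi(\sigma_j)$ to a nonzero multiple of $\sigma_j'$.

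This is clear for $j=1$. Assume it for some $j<d$. By \eqref{eq:prop}, the class $\Phi(e_j)\circ\Phi(\sigma_j)=\pm\phi_{j-1}(v)$ is a nonzero multiple of $v'$. By the previous paragraph, $\Phi(e_j)$ is a nonzero multiple of $e_j'$. The corresponding triangles are therefore isomorphic, which proves the claim for $j+1$.

By \eqref{eq:detect}, the reduced forms $f$ and $g\circ\phi_0$ have the same zeros. So they are proportional, and a multiple of $\phi_0$ is the required $\psi$.
\end{proof}

\section{Fourier--Mukai equivalences of Kuznetsov components}\label{sec:fm}

\subsection{Kernels}
Let $y_1,\dots,y_N$ be a second set of coordinates on $V$. We grade $\CC[x,y]$ by
\[
\widetilde\Gamma=\ZZ^3/\langle(d,0,-2),(0,d,-2)\rangle,\qquad
\deg x_i=(1,0,0),\quad\deg y_i=(0,1,0).
\]
The element $(a,a',b)$ has charge $2a+2a'+db$ and parity $b$. Differentials have degree $(0,0,1)$. A $\widetilde\Gamma$-graded factorization $K$ of $g(y)-f(x)$ defines a functor
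\[
\Phi_K(E)=\bigoplus_{(a',b)\in\Gamma}\bigl(E\otimes^{\mathbf L}_{\CC[x]}K\bigr)^{(0,a',b)}.
\]

We use the theorem of Ballard, Favero and Katzarkov \cite[Theorem 1.1 and Section 5]{BFK}, which does not require isolated singularities. It says that $K\mapsto\Phi_K$ identifies the derived category of such factorizations, not necessarily finitely generated, with the category of coproduct-preserving quasi-functors between the large factorization categories of $f$ and $g$. The compact kernels are the direct summands of finitely generated ones.

For $\psi\in\GL(V)$ with $g\circ\psi=f$, define a kernel with zero differential by
\[
Q_\psi=\bigoplus_{i\in\ZZ/d}\CC[x]\,m_i,\qquad
\deg m_i=(-i,i,0),\qquad
y_jm_i=(y_j\circ\psi)\,m_{i+1}.
\]
Its functor is $\psi_*$. In particular, the identity functor has a compact kernel. Composition with a dg equivalence is an equivalence between functor categories, so every dg equivalence has a compact kernel. A summand of a graded matrix factorization is again one, by the Krull--Schmidt property. Hence a dg equivalence is represented by a minimal matrix factorization of finite rank.

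\begin{proof}[Proof of Theorem~\ref{thm:mf}(2)]
Let $(K,\delta)$ be a minimal kernel of $\Phi$, which we have normalized so that $\Phi(k(-i))\cong k(-i)$. Decompose $K/(x)K$ according to the first degree modulo $d$. Up to regrading, the summands are the minimal factorizations $\Phi(k(-i))$ for $0\le i<d$. So each summand is isomorphic to the Koszul factorization of $k$.

Lifting bases, we can therefore write $K=\bigoplus_{p=0}^NK_p$, where $K_p$ is free on the elements
\[
m_i\theta_I,\qquad i\in\ZZ/d,\quad|I|=p,\qquad\deg(m_i\theta_I)=(-i,i+p,-p).
\]
Modulo $(x)$, the operator $\delta$ is the differential of the Koszul factorization in the variables $y$.

The generators of $K_p$ have parity $p$ and charge $-p(d-2)$. A component $K_p\to K_{p'}$ of $\delta$ can thus be nonzero only if $p-p'$ is odd. Its entries are then polynomials of degree $e$, where
\[
2e=d-(p-p')(d-2).
\]
If $p-p'\ge3$, then $e\le0$, and the component vanishes by minimality. So $\delta$ is the sum of an operator $\partial\colon K_p\to K_{p-1}$ and of terms that raise $p$. It follows that $\partial^2=0$.

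Modulo $(x)$, the complex $(K_\bullet,\partial)$ is a direct sum of $d$ Koszul resolutions of $\CC[y]/(y)$. Its terms are free over $\CC[x]$. By the graded Nakayama lemma, it is a resolution of $Q=K_0/\partial K_1$, and $Q$ is free over $\CC[x]$ with basis $(m_i)$. The equation $\delta^2=g(y)-f(x)$ on $K_0$ shows that $g(y)-f(x)$ kills $Q$. So the projection $K\to Q$ is a morphism of factorizations, where $Q$ has zero differential.

The kernel of this projection has a finite filtration by the subfactorizations
\[
Z_p=\partial K_{p+1}\oplus\bigoplus_{p'>p}K_{p'}\qquad(p\ge0).
\]
In the quotient $Z_p/Z_{p+1}=\partial K_{p+1}\oplus K_{p+1}/\partial K_{p+2}$, the differential maps the second summand isomorphically onto the first. These quotients are thus contractible, and $\Phi\cong\Phi_Q$.

For reasons of degree, $y_jm_i=(y_j\circ\psi_i)\,m_{i+1}$ for some linear maps $\psi_i\colon V\to V$. The functor $\Phi_Q$ takes the extension $M_2(v)(-i)$ of $k(-i)$ by $k(-i-1)$ to the extension $M_2(\psi_iv)(-i)$. So $\psi_i$ is a nonzero multiple of $\phi_i$. By \eqref{eq:prop}, we have $\psi_i=c_i\phi_0$ with $c_i\in\CC^*$.

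Choose $c$ with $c^d=\prod_{i\in\ZZ/d}c_i$. Rescaling the $m_i$ makes every $\psi_i$ equal to $\psi=c\phi_0$. Since $g(y)-f(x)$ kills $Q$, we have $g\circ\psi=f$. Hence $Q\cong Q_\psi$ and $\Phi\cong\psi_*$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:criterion}]
Let $f$ and $g$ be equations of $X$ and $X'$. By Theorem~\ref{thm:orlov}, we may regard $\Phi$ as an equivalence $\MF(f)\to\MF(g)$.

For Theorem~\ref{thm:main}, put $t=\gcd(d,n+1)$. Then $\Phi$ commutes with $(t)$ on $\MF_0(f)$ by Lemma~\ref{lem:serre}. For Theorem~\ref{thm:criterion}, suppose that $\Phi$ commutes with $\bO^a$, where $d\nmid a$, and put $t=\gcd(d,a)$. Then $\Phi$ commutes with $(t)$ because $(d)=[2]$.

In both cases $t$ is a proper divisor of $d$, so $2t\le d<N$. Theorem~\ref{thm:mf} shows that $X$ and $X'$ are projectively isomorphic, and that $\Phi$ is standard if it is of Fourier--Mukai type. Conversely, a standard equivalence commutes with $\bO$.

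It remains to prove uniqueness. If $\Phi\cong(\gamma)\circ\psi_*$, then $\gamma$ is determined by $\Phi(k)\cong k(\gamma)$. The class of $\psi$ in $\operatorname{PGL}(V)$ is determined by the action of $\Phi$ on the projectivization of $\Hom(k,k(-1)[1])=V$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aut}]
A smooth hypersurface is reduced and is not a cone. The Picard group of $X$ is torsion-free and $\omega_X\cong\cO_X(d-n-1)$. So every automorphism of $X$ preserves $\cO_X(1)$ and is projective. The induced functors commute with $\bO$ and $[1]$. By Theorem~\ref{thm:main}(2), the group in question is $\Aut(X)\times\Gamma$. Finally, $\Gamma\cong\ZZ\times\ZZ/\gcd(d,2)$.
\end{proof}

\begin{rem}\label{rem:sharp}
There are non-isomorphic smooth cubic fourfolds with equivalent Kuznetsov components \cite{Per}. So both parts of Theorem~\ref{thm:main} fail for $(d,n)=(3,5)$.

For a general cubic sevenfold $X$, Iliev and Manivel \cite{IM} construct a $3$-spherical object $E\in\Ku(X)$. The associated spherical twist $T_E$ is not standard. Indeed, $\Aut(X)$ is trivial, $\Gamma\cong\ZZ$ and $T_E(E)\cong E[-2]$, so a standard $T_E$ would be the shift $[-2]$. We would then have a triangle
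\[
\Hom^\bullet(E,k)\otimes E\longrightarrow k\longrightarrow k[-2].
\]
Its second map vanishes by \eqref{eq:extk}, so $k$ would be a shift of $E$. This is impossible, since $\Hom(k,k[1])=\bigwedge^3V\ne0$.
\end{rem}

\end{document}
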